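\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rk}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title[Stable type II blow-up without symmetry]{Stable type II blow-up for the Yang--Mills heat flow without symmetry in all dimensions $d\ge 10$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
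We study the Yang--Mills heat flow $\partial_tA=-D_A^*F_A$ on an arbitrary $SO(d)$-bundle over an arbitrary closed Riemannian manifold of dimension $d\ge10$, and on $\R^d$. We prove that there is an open set of initial connections, dense for the $W^{1,2}$ distance, whose solutions blow up in finite time at one point by concentrating a fixed Yang--Mills connection at the scale
\[
\lambda(t)\sim c(A_0)(T-t)^{\frac1\gamma}\quad(d\ge11),\qquad
\lambda(t)\sim c_*\sqrt{\frac{T-t}{|\log(T-t)|}}\quad(d=10).
\]
Here $\gamma=\frac12\big(d-4-\sqrt{(d-6)^2-12}\big)$ and $c_*$ is universal. Thus type II singularities of the flow cannot in general be removed by a small perturbation of the data. No symmetry is assumed. The proof is based on a gauge-invariant maximum principle for $\partial_t^2A$.
\end{abstract}
\maketitle

\noindent\textbf{KEYWORDS:} Yang--Mills heat flow; Type II blow-up; Stability without symmetry.

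\noindent\textbf{MSC:} 35B44, 35B35, 35K55, 58E15

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d$, or $\R^d$, and let $\mathcal P$ be a principal $SO(d)$-bundle over $M$. On $\R^d$ we trivialize $\mathcal P$ and consider only connections that are bounded with all their derivatives. A connection $A$ has a covariant derivative $\nabla$, a covariant exterior derivative $D_A$, and a curvature $F_{jk}=\partial_jA_k-\partial_kA_j+[A_j,A_k]$. The Yang--Mills heat flow is the gradient flow of $\frac12\int_M|F_A|^2$:
\begin{equation}\label{flow}
\partial_tA=E(A):=-D_A^*F_A,\qquad A(0)=A_0 .
\end{equation}
In components, $E(A)_k=\nabla^jF_{jk}$. Smooth data have a unique smooth solution on a maximal interval $[0,T)$, and if $T<\infty$ the curvature is unbounded; see \cite{DK,St,We}. The blow-up is of type I if $(T-t)\sup_M|F|$ stays bounded, and of type II otherwise.

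Most of what is known about blow-up concerns $SO(d)$-equivariant connections on $\R^d$. With $r=|x|$ and $v\wedge w:=vw^\top-wv^\top\in\mathfrak{so}(d)$, these are
\[
A_u:=\frac{u(r)}{r^2}\,(x\wedge e_j)\,dx^j ,
\]
and for them \eqref{flow} reduces to
\begin{equation}\label{eqv}
\partial_tu=\partial_r^2u+\frac{d-3}{r}\partial_ru-\frac{d-2}{r^2}u(1-u)(2-u).
\end{equation}
Replacing $u(r)$ by $u(r/\lambda)$ multiplies the energy by $\lambda^{d-4}$, so the flow is supercritical for $d\ge5$.

On closed manifolds the flow is global for $d\le3$ by R\aa de \cite{Ra} and for $d=4$ by Waldron \cite{Wa}. For $d\ge5$ it can blow up \cite{Na,Gr,Ga}. For $5\le d\le9$, Weinkove \cite{We} wrote down explicit self-similar solutions, and Donninger, Glogi\'c and Sch\"orkhuber \cite{DS,GS} proved that they are stable in the equivariant class. Without symmetry, Kim and Lee \cite{KL} obtained stability of finite codimension for these solutions, and Greilhuber and Wallauch \cite{GW} proved mode stability for $d=5$.

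For $d\ge10$, Bizo\'n and Wasserman \cite{BW} showed that \eqref{eqv} has no smooth self-similar blow-up. For $d\ge11$, Yi \cite{Yi}, and then Bensouilah, Duong and Ghoul \cite{BDG}, constructed type II solutions of \eqref{eqv} which concentrate a stationary solution at the scale $(T-t)^{l/\gamma}$, $l=1,2,\dots$. The regime $l=1$ is stable under equivariant perturbations. Yi conjectured that type II blow-up also occurs for $d=10$, with a different rate. Related results for the corotational harmonic map flow are in \cite{Bi,GIN,Gh}. Collot \cite{Co} constructed nonradial type II solutions of the supercritical semilinear heat equation; there unstable directions have to be tuned.

These works leave open whether the type II mechanism is stable for the Yang--Mills flow itself, or only for its reduction \eqref{eqv}. We prove that it is stable for the full flow, on every closed manifold and in every dimension $d\ge10$.

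Let $Q$ be the stationary solution of \eqref{eqv} with $Q(r)=\frac12r^2+O(r^4)$ at the origin, and put $W:=1-Q$. For $d\ge10$ we have (Lemma \ref{lemQ})
\[
W(r)\sim\alpha r^{-\gamma}\ \text{ as }r\to\infty,\qquad\alpha>0,\qquad\gamma=\frac{d-4-\sqrt{(d-6)^2-12}}{2}.
\]
Note that $\gamma(d-4-\gamma)=d-2$, that $\gamma=2$ for $d=10$, and that $1<\gamma<2$ for $d\ge11$. The connection $A_Q$ is asymptotic to the singular cone $A_\infty$ given by $u\equiv1$. For $d=10$ we set
\begin{equation}\label{kappa}
\kappa:=\frac8\alpha\int_0^\infty W^3r^3\,dr\in(0,\infty).
\end{equation}

\begin{thm}\label{main}
Let $d\ge10$ and let $M$, $\mathcal P$ be as above. There is a nonempty set $\mathcal O$ of smooth connections on $\mathcal P$, open for the $C^{10}$ topology, such that for every $A_0\in\mathcal O$ the solution of \eqref{flow} blows up at a finite time $T$. There are points $p(t)\to p_T\in M$ and scales $\lambda(t)\to0$ with the following properties as $t\to T$.

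\noindent\textnormal{(i)} In normal coordinates at $p(t)$, rescaled by $\lambda(t)$, the connection $A(t)$ converges modulo gauge to $A_Q$ in $C^3_{loc}(\R^d)$. Moreover $\sup_M|F(t)|\simeq\lambda(t)^{-2}$.

\noindent\textnormal{(ii)} The blow-up is of type II, with the rate
\begin{equation}\label{rates}
\lambda(t)=(1+o(1))\begin{cases}
c(A_0)\,(T-t)^{1/\gamma},\quad c(A_0)>0,& d\ge11,\\[4pt]
\dfrac{2}{\sqrt\kappa}\sqrt{\dfrac{T-t}{|\log(T-t)|}},& d=10 .
\end{cases}
\end{equation}

\noindent\textnormal{(iii)} $A(t)$ converges smoothly on $M\setminus\{p_T\}$. The parabolic rescalings at $(p_T,T)$ converge modulo gauge to the static cone $A_\infty$ in $C^2_{loc}(\R^d\setminus\{0\})$, uniformly on bounded time intervals.

Furthermore, given a smooth connection $A^\flat$, a point $o\in M$ and $\delta>0$, there is $A_0\in\mathcal O$ with $A_0=A^\flat$ outside $B_\delta(o)$ and $\|A_0-A^\flat\|_{W^{1,2}}<\delta$.
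\end{thm}

\begin{rk}
Kelleher and Streets \cite{KS} proposed to study generic singularities of \eqref{flow} through the stability of shrinking solitons, in analogy with mean curvature flow; see also \cite{CZ}. Theorem \ref{main} shows that for $d\ge10$ a description of generic singularities must include type II blow-up with a singular static tangent flow. We know of no earlier type II singularity of \eqref{flow} that was shown to persist under all small perturbations. The case $d=10$ also confirms the conjecture of \cite{Yi}, since on $\R^d$ our set $\mathcal O$ contains compactly supported equivariant data.
\end{rk}

\begin{rk}
The structure group is $SO(d)$ throughout, and we make no claim about perturbations in a larger group or about the rates with $l\ge2$. The set $\mathcal O$ is defined by explicit inequalities (Definition \ref{adm}). We do not use the solutions of \cite{Yi,BDG}, and we do not prove that those particular solutions enter $\mathcal O$.
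\end{rk}

The equivariant proofs write the solution as an approximate profile plus a remainder which is negligible at the scale $\sqrt{T-t}$. Without symmetry this meets two obstacles. The remainder contains slowly decaying gauge modes, and for $d\ge14$ the linearized flow also has non-gauge modes that decay more slowly than the mode driving the blow-up (Remark \ref{slow}). All these modes are static at the linear level. We therefore estimate the gauge-covariant quantities
\[
E=\partial_tA,\qquad G=\partial_t^2A .
\]
By Kato's inequality $|G|$ is a subsolution of a scalar heat equation, whose potential near $A_Q$ is essentially at most $2(d-2)r^{-2}$. The function $r^{-2-\gamma}$ is a supersolution for this potential when $d\ge10$, and it decays one power faster than $E$. Hence $E$ hardly changes in time away from the shrinking core. The rest of the argument is elliptic, at a fixed time: $A$ is close to $A_Q$ because $E$ is small, and $E$ is close to the scaling mode because $G$ is small. For $d\ge11$, comparing these two descriptions of $E$ gives the rate. For $d=10$ one more order is needed, and we obtain it from a scalar heat equation for the integral of the Euler form over balls.

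Several ingredients are borrowed. The parameter $b=-\lambda\dot\lambda$ and the corrector $T_1$ in our initial data come from the modulation method of \cite{MRR,GIN,Yi}, and our bound on $G$ plays the role of the higher order energies used there. The Weitzenb\"ock formulas are those of Bourguignon and Lawson \cite{BL}, and Casimir operators were used to compute the Jacobi spectrum of canonical connections by Laquer \cite{La}. The mechanism by which a neutral mode produces a logarithm was found formally by Biernat \cite{Bi} for harmonic maps; see also \cite{Gh}.

Section \ref{s2} treats the linearized operator, and Section \ref{s3} fixes the gauge, the centre and the scale. Section \ref{s4} describes the initial data and the bootstrap assumption. In Section \ref{s5} we estimate the remainder and $G$. Sections \ref{s6} and \ref{s7} give the law for $\lambda$, and Section \ref{s8} closes the bootstrap.

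\subsection*{Notations}
We write $\Lambda=r\partial_r$ and $\jx=1+|x|$. We fix a smooth radial cut-off $\chi$ with $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. The symbol $*$ denotes a bilinear contraction with bounded coefficients. We write $f\lesssim g$ if $f\le Cg$, and $f\simeq g$ if $f\lesssim g\lesssim f$. The subscript $Q$ refers to $A_Q$.

The norm of a tensor $a$ on $\R^d$ in $C^{k,1/2}_\nu$ is the supremum over $x$ of $\jx^{-\nu}$ times the $C^{k,1/2}(B_{1/2})$ norm of $z\mapsto a(x+\jx z)$. Thus $|\partial^ja|\lesssim\jx^{\nu-j}$ for $j\le k$. We abbreviate
\[
X_\nu:=C^{3,1/2}_\nu,\qquad Y_\nu:=C^{1,1/2}_\nu .
\]

\section{On the linearized operator $\LL$}\label{s2}

For a $1$-form $a$ with values in the adjoint bundle, let
\[
(\RR_Aa)_k:=2[F_{kj},a^j],\qquad\LL_A:=\nabla^*\nabla+\mathrm{Ric}-\RR_A .
\]
We write $\LL$ and $\LL_\infty$ for the operators of $A_Q$ and $A_\infty$. Expanding the curvature gives
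\begin{equation}\label{expand}
E(A+a)=E(A)-\LL_Aa+D_AD_A^*a+N(a),\qquad N(a)=a*\nabla a+a*a*a .
\end{equation}
Since $D_A^*E(A)=0$ for every $A$, along the flow we have
\begin{equation}\label{evol}
\partial_tF=D_AE,\qquad G:=\partial_tE=-\LL_AE,\qquad(\partial_t+\LL_A)G=E*\nabla E .
\end{equation}

\subsection{The ground state and the curvature term}

\begin{lem}\label{lemQ}
The function $Q$ is defined on $[0,\infty)$, and for $r>0$
\begin{equation}\label{Qineq}
0<W<1,\qquad0<\Lambda Q<1-W^2 .
\end{equation}
As $r\to\infty$, we have $W=\alpha r^{-\gamma}(1+O(r^{-2}))$ and $\Lambda Q=\alpha\gamma r^{-\gamma}(1+O(r^{-2}))$ with $\alpha>0$, and $\Lambda^kW=O(r^{-\gamma})$ for all $k$.
\end{lem}

\begin{proof}
The function $Q/r^2$ solves a regular radial equation in $\R^{d+2}$. So $Q$ exists near $0$ as a smooth function of $r^2$, and substitution gives
\begin{equation}\label{Q0}
Q=\tfrac12r^2-\tfrac{3(d-2)}{8(d+2)}r^4+O(r^6).
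\end{equation}
The equation is $\Lambda^2W+(d-4)\Lambda W+(d-2)W(1-W^2)=0$. Hence $z:=-\Lambda W/W$ solves
\[
\Lambda z=z^2-(d-4)z+(d-2)(1-W^2).
\]
While $0<W<1$, the right side is positive at $z=0$ and negative at $z=\gamma$. Thus $0<z<\gamma$ for all $r>0$, and $W$ is positive and decreasing. If its limit were positive, then $z\to0$ while $\Lambda z$ would have a positive limit. So $W\to0$.

Since $d-4-2\gamma\ge2$, the positive function $\zeta=\gamma-z$ satisfies $\Lambda\zeta\le-2\zeta+(d-2)W^2$. This gives first $\zeta\to0$, then $W=O(r^{-\gamma'})$ for some $\gamma'>1$, and then $\zeta=O(r^{-2})$. The asymptotics follow by integration and from the equation.

Finally, $k=1-W^2-\Lambda Q$ is positive for small $r$ by \eqref{Q0}. It satisfies $\Lambda k+(d-2)Wk=(d-4)Q\Lambda Q>0$, so it stays positive.
\end{proof}

In an orthonormal basis containing $x/r$, the curvature of $A_u$ is $F_{jk}=k_{jk}\,e_j\wedge e_k$. Here $k_{jk}$ equals $k_{rad}=\Lambda u/r^2$ if one index is radial, and $k_{tan}=u(2-u)/r^2$ otherwise. For $u=Q$, both have a negative $r^2$ coefficient by \eqref{Q0}. So $|F_Q|^2$ has a nondegenerate local maximum at $0$.

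\begin{lem}\label{kato}
Pointwise, $\RR_{A_Q}\le V:=2(d-2)(1-W^2)r^{-2}$ and $\RR_{A_\infty}\le2(d-2)r^{-2}$.
\end{lem}

\begin{proof}
For $n\in\{d-1,d\}$ let $\RR^{(n)}$ be the operator on $\R^d\otimes\mathfrak{so}(d)$ defined by the curvature with $F_{jk}=e_j\wedge e_k$ for $j,k\le n$ and all other components zero. Then
\begin{equation}\label{casimir}
\RR^{(n)}=2\sum_{j<k\le n}(e_j\wedge e_k)\otimes\mathrm{ad}(e_j\wedge e_k)=\mathsf C_1+\mathsf C_2-\mathsf C_{12},
\end{equation}
where $\mathsf C_1,\mathsf C_2,\mathsf C_{12}$ denote the Casimir operator $-\sum_{j<k\le n}(e_j\wedge e_k)^2$ of $\mathfrak{so}(n)$ on the two factors and on their product. Its value on the representation of $SO(n)$ with highest weight $(m_i)$ is $\sum m_i(m_i+n-2i)$. This is $0$ on $\R$, $n-1$ on $\R^n$, $2(n-2)$ on $\bigwedge^2\R^n$, and at least $2(n-2)$ on all other irreducible representations.

For $n=d$ the product has no trivial summand, so $\RR^{(d)}\le\mathsf C_2=2(d-2)$. For $n=d-1$ the product is $(\R\oplus\R^n)\otimes(\R^n\oplus\bigwedge^2\R^n)$. The operator vanishes if the first factor is $\R$. It is at most $2(n-1)$ on $\R^n\otimes\R^n$, and at most $2(n-2)$ on $\R^n\otimes\bigwedge^2\R^n$. So $\RR^{(d-1)}\le2(d-2)$ as well.

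With $e_d=x/r$ we have $\RR_{A_u}=k_{rad}\RR^{(d)}+(k_{tan}-k_{rad})\RR^{(d-1)}$. Both coefficients are nonnegative for $u\equiv1$, and also for $u=Q$ by \eqref{Qineq}. Hence $\RR_{A_u}\le2(d-2)k_{tan}$.
\end{proof}

\subsection{A supersolution}
Let $H:=\jx^{-2}$ if $d\ge11$ and $H:=\jx^{-5/2}$ if $d=10$.

\begin{lem}\label{super}
There is a radial, $C^1$, piecewise smooth function $\phi$ on $\R^d$ such that
\[
\phi\simeq\jx^{-2-\gamma},\qquad\Lambda\phi\ge-(2+\gamma)\phi,\qquad-\Delta\phi-V\phi\gtrsim H\phi ,
\]
and $|\partial^j\phi|\lesssim\jx^{-j}\phi$ for $j=1,2$.
\end{lem}

\begin{proof}
For $d\ge11$ we have $d-6-2\gamma>0$, and $\phi=r^{-2-\gamma}$ satisfies
\[
-\Delta\phi-V\phi=\big(d-6-2\gamma+2(d-2)W^2\big)r^{-2}\phi .
\]
For $d=10$ take $\phi=r^{-4}h$ with the increasing function $h=1-c\jx^{-1/2}$. Then
\[
-\Delta\phi-V\phi=r^{-6}\big(16W^2h+c\Lambda^2\jx^{-1/2}\big).
\]
Since $\Lambda^2\jx^{-1/2}\sim\frac14r^{-1/2}$ at infinity and $W>0$, the bracket is $\gtrsim\jx^{-1/2}$ if $c>0$ is small.

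In both cases, replace $\phi$ on $r\le r_0$ by the polynomial $c_1-c_2r^2$ that matches it to first order at $r_0$. Then $c_2/c_1\simeq r_0^{-2}$. As $V$ is bounded, $-\Delta\phi-V\phi\ge\phi$ on this ball if $r_0$ is small. The quotient $\Lambda\phi/\phi$ decreases on $[0,r_0]$, so its lower bound is preserved.
\end{proof}

\subsection{Kernel and weighted estimates}
We use the Fredholm theory of Lockhart and McOwen \cite{LM}, in its H\"older version \cite{MP,Ma}. Let $P$ be either $\LL$, or $\nabla_Q^*\nabla_Q$ acting on $\mathfrak{so}(d)$-valued functions. At infinity, $P$ converges at a power rate to the corresponding operator $P_\infty$ of the cone. We have
\[
P_\infty=-\partial_r^2-\tfrac{d-1}r\partial_r+r^{-2}S,
\]
where $S$ is a self-adjoint elliptic operator on the sphere. By Lemma \ref{kato}, $S\ge-2(d-2)\ge-(d-2)^2/4$. So the indicial roots, that is, the degrees of the nonzero homogeneous solutions of $P_\infty a=0$, form a discrete subset of $\R$. The multiplicity of a root is the dimension of the space of such solutions. The theory states the following.

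\smallskip
\noindent(F) \emph{If $\nu$ is not a root, then $P\colon C^{k+2,1/2}_\nu\to C^{k,1/2}_{\nu-2}$ is Fredholm, and its cokernel is dual to the kernel at the weight $2-d-\nu$. The kernel is constant on intervals of weights that contain no root. When $\nu$ increases past a root other than $-\frac{d-2}2$, the dimension of the kernel grows by at most the multiplicity of that root.}

\begin{lem}\label{roots}
The operator $\nabla_Q^*\nabla_Q$ on functions has no indicial root in $[2-d,0]$. The only possible indicial roots of $\LL$ in $[-\frac{d-2}2,-1]$ are $-1-\gamma$, with multiplicity at most $1$, and $-2$, with multiplicity at most $d$.
\end{lem}

\begin{proof}
The connection $A_\infty$ is pulled back from $S^{d-1}$. It makes $x/r$ parallel and induces the Levi-Civita connection on the tangent bundle $TS$ of the sphere. So the adjoint bundle is $TS\oplus\bigwedge^2TS$, which has no nonzero parallel section. Hence $S>0$ on functions, and this is the first claim.

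Let $\LL_\infty a=0$ with $a$ homogeneous of degree $\nu\in[-\frac{d-2}2,-1]$. Linearizing the identity $D_A^*E(A)=0$ at $A_\infty$ gives $\nabla^*\nabla D^*a=D^*\LL_\infty a=0$. The degree of $D^*a$ lies in $[2-d,0]$, so $D^*a=0$. Since $x^kF_{kj}=0$ on the cone,
\[
\nabla^*\nabla(x^ka_k)=x^k(\RR_{A_\infty}a)_k+2D^*a=0 .
\]
The degree of $x^ka_k$ also lies in $[2-d,0]$, so $x^ka_k=0$. Thus $a=r^h\beta$, where $h=\nu+1$ and $\beta$ is the pull-back of a coclosed $1$-form on the sphere. The equation becomes
\[
\mathscr J\beta=h(h+d-4)\beta,\qquad\mathscr J:=\nabla^*\nabla+(d-2)-\RR^{(d-1)} .
\]
The map $h\mapsto h(h+d-4)$ is injective and nonpositive on $[-\frac{d-4}2,0]$.

On a homogeneous bundle over $S^{d-1}=SO(d)/SO(d-1)$, the operator $\nabla^*\nabla$ is the Casimir operator $\mathsf C$ of $SO(d)$ acting on sections, minus that of $SO(d-1)$ acting on the fibre. By \eqref{casimir}, $\mathscr J=\mathsf C-\mathsf C_2$. That is, $\mathscr J=\mathsf C-(d-2)$ on forms with values in $TS$, and $\mathscr J=\mathsf C-2(d-3)$ on forms with values in $\bigwedge^2TS$.

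In the first case only the trivial representation gives a nonpositive eigenvalue. By Frobenius reciprocity it occurs once. The eigenvalue is $-(d-2)$, so $h=-\gamma$. In the second case only the trivial and the vector representations can do so. The $SO(d-1)$-module $\R^{d-1}\otimes\bigwedge^2\R^{d-1}$ contains no trivial summand and contains $\R^{d-1}$ once. So the trivial representation does not occur and the vector representation occurs once. The eigenvalue is $5-d$, so $h=-1$.
\end{proof}

\begin{rk}\label{slow}
The representation on trace-free symmetric matrices gives a coclosed eigenform of $\mathscr J$ with eigenvalue $2d-2(d-3)=6$. So $r^h\beta$ is a static Jacobi field of the cone for the positive root of $h(h+d-4)=6$. At $r=\sqrt{T-t}$ its scale-invariant size is $(T-t)^{h/2}$, whereas that of $W(r/\lambda(t))$ is $(T-t)^{(2-\gamma)/2}$. One has $h<2-\gamma$ exactly when $d\ge14$. This remark is not used below.
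\end{rk}

We now fix
\begin{equation}\label{sigma}
\vartheta:=\tfrac34(\gamma-1),\qquad0<\sigma\le\tfrac16(\gamma-1),
\end{equation}
with $\sigma$ so small that $\LL$ has no root in $[-1,\sigma-1]$, and that $\sigma\le2-\gamma$ if $d\ge11$.

Scaling and translations give the coclosed Jacobi fields
\[
Z_0:=i_xF_Q=A_{\Lambda Q}\in X_{-1-\gamma},\qquad Z_k:=i_{e_k}F_Q\in X_{-2}\quad(1\le k\le d),
\]
which lie in the kernel of $\LL$. By Lemma \ref{lemQ}, for some $c_Z>0$,
\begin{equation}\label{Zasym}
|Z_0|=c_Zr^{-1-\gamma}(1+O(r^{-2}))\quad\text{as }r\to\infty .
\end{equation}
Define $\pi_0(a):=\langle F_Q,D_Qa\rangle(0)$ and $\pi_k(a):=\partial_k\langle F_Q,D_Qa\rangle(0)$. The Bianchi identity gives
\[
\langle F_Q,D_QZ_0\rangle=(2+\tfrac12\Lambda)|F_Q|^2,\qquad\langle F_Q,D_QZ_k\rangle=\tfrac12\partial_k|F_Q|^2 .
\]
So the matrix $(\pi_j(Z_k))_{0\le j,k\le d}$ is diagonal and invertible, and $\pi_0(Z_0)=2|F_Q(0)|^2$.

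\begin{prop}\label{lin}
For $a\in X_\nu$ we have
\begin{align}
\|a\|_{X_\nu}&\lesssim\|\LL a\|_{Y_{\nu-2}}+|\pi_0(a)|&&\text{if }\nu=\vartheta-1-\gamma,\label{lin1}\\
\|a\|_{X_\nu}&\lesssim\|\LL a\|_{Y_{\nu-2}}+\sum_{k=0}^d|\pi_k(a)|&&\text{if }-1\le\nu\le\sigma-1 .\label{lin2}
\end{align}
\end{prop}

\begin{proof}
The weight $-\frac{d-2}2$ is not a root, so a kernel element $a$ at this weight decays at a strictly faster rate. We may then integrate by parts. By the inequalities of Kato and Hardy and Lemma \ref{kato},
\[
0=\int|\nabla a|^2-\langle\RR_{A_Q}a,a\rangle\ge\int\Big(\frac{(d-2)^2}{4r^2}-V\Big)|a|^2 .
\]
The bracket is positive because $d\ge10$, so $a=0$.

Note that $-1-\gamma<\vartheta-1-\gamma<-2$. By (F) and Lemma \ref{roots}, the kernel is spanned by $Z_0$ in the case \eqref{lin1}, and by $Z_0,\dots,Z_d$ in the case \eqref{lin2}. The range is closed, and the listed functionals separate the kernel. This proves both estimates.
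\end{proof}

\section{Decomposition of the solution}\label{s3}

\subsection{Choice of gauge}
We call a connection $B$ on $\R^d$ \emph{centred} if $|F_B|^2-|F_Q|^2$ and its gradient vanish at $0$. We call it \emph{$\delta$-close} if it is equivalent, by a gauge transformation in $C^{4,1/2}_{loc}$, to $A_Q+a$ with $\|a\|_{X_{-1}}<\delta$.

\begin{lem}\label{gauge}
There is $\delta_0>0$ such that every centred, $\delta_0$-close connection $B$ is gauge equivalent to $A_Q+a$, where $D_Q^*a=0$, $\|a\|_{X_{-1}}\lesssim\delta_0$ and
\begin{equation}\label{rigid}
\|a\|_{X_\nu}\lesssim\|E(A_Q+a)\|_{Y_{\nu-2}}\qquad\text{for }\nu=-1\text{ and }\nu=\tfrac\sigma2-1 .
\end{equation}
Moreover, the Hessian of $|F_B|^2$ at $0$ is uniformly negative definite.
\end{lem}

\begin{proof}
The map $(\xi,a')\mapsto D_Q^*\big(e^\xi\cdot(A_Q+a')-A_Q\big)$ is smooth from $C^{4,1/2}_0\times X_{-1}$ to $C^{2,1/2}_{-2}$. Its derivative in $\xi$ at the origin is $\nabla_Q^*\nabla_Q$, up to sign. This operator has no decaying kernel by the maximum principle. By (F) and Lemma \ref{roots} it is therefore invertible at the weight $0$. The implicit function theorem now gives the gauge.

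By \eqref{expand}, $\LL a=N(a)-E(A_Q+a)$, and $\|N(a)\|_{Y_{\nu-2}}\lesssim\|a\|_{X_{-1}}\|a\|_{X_\nu}$. Being centred is gauge invariant, so
\begin{equation}\label{piquad}
|\pi_k(a)|\lesssim\|a\|_{C^2(B_1)}^2,\qquad0\le k\le d .
\end{equation}
Insert these bounds in \eqref{lin2}. Since $a\in X_{-1}\subset X_\nu$, the quadratic terms can be absorbed for small $\delta_0$. The last claim follows by continuity from the case $a=0$.
\end{proof}

\subsection{Centre and scale}
Multiplying the metric of $M$ by a constant only rescales time in \eqref{flow}, and does not affect the form of (i)--(iii) in Theorem \ref{main}. Given a small $\eps>0$, we may therefore assume
\begin{equation}\label{flat}
\operatorname{inj}(M)\ge20,\qquad|\nabla^j\mathrm{Rm}|\le\eps\quad(j\le12).
\end{equation}
Fix $o\in M$. Over $B_{10}(o)$, fix a trivialization of $\mathcal P$ and a radially parallel orthonormal frame. For $p$ near $o$, the frame defines a normal chart $\Phi_p$ centred at $p$.

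The \emph{model} of a connection $A$ at $(p,\lambda)$ is the pull-back, under $y\mapsto x=\lambda y$, of the connection
\[
\chi\,\Phi_p^*A+(1-\chi)A_\infty\quad\text{on }\R^d .
\]
Since $A_\infty$ is dilation invariant, a small change of $(A,p,\lambda)$ changes the model by a small form supported in a fixed compact set. So $\delta$-closeness of the model is an open condition.

We call $(p,\lambda)$ a \emph{centre} of $A$ if the model is centred, that is, if
\begin{equation}\label{centre}
|F_A|^2(p)=\lambda^{-4}|F_Q(0)|^2,\qquad\nabla|F_A|^2(p)=0 .
\end{equation}
If the model is also $\delta_0$-close, then $p$ is a nondegenerate critical point, so the centre varies smoothly with $A$. Along the flow we put
\[
b:=-\lambda\dot\lambda,\qquad m:=b\lambda^{\gamma-2}=-\tfrac1\gamma\tfrac{d}{dt}\lambda^\gamma .
\]
Differentiating \eqref{centre} gives the modulation equations
\begin{equation}\label{mod}
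\langle F,D_AE\rangle(p)=\lambda^{-6}\,b\,\pi_0(Z_0),\qquad\nabla^2|F|^2(p)\,\dot p=-2\nabla\langle F,D_AE\rangle(p).
\end{equation}
In particular $b$ and $\dot p$ at a given time are determined by the connection at that time. From now on
\[
r:=\operatorname{dist}(\cdot,p),\qquad\ell:=\min(r+\lambda,1).
\]
For $r\le8$ we have $\ell\simeq\lambda\jy$, and in the chart $\Phi_p$
\begin{equation}\label{metric}
|\partial^j(g_{ik}-\delta_{ik})|\lesssim\eps\ell^{2-j}\qquad(j\le10).
\end{equation}

\section{Description of initial data and bootstrap assumption}\label{s4}

The constants are chosen in the following order. First come $C_0=C_0(d)$ and a large $K=K(d)$. Then $\eps$ is chosen small in terms of $d$ and $K$, and the metric is dilated so that \eqref{flat} holds. Last, $\lambda_*>0$ is chosen small in terms of all of these. Implicit constants depend only on $d$ and $K$.

\begin{definition}\label{adm}
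A smooth connection $A_0$ is \emph{admissible} if it has a centre $(p_0,\lambda_0)$ with $\operatorname{dist}(p_0,o)+\lambda_0<\lambda_*$ such that the following hold.

\noindent(i) Its model is $C_0\eps$-close, and $\|\Phi_{p_0}^*A_0-A_\infty\|_{C^5(\frac12\le|x|\le4)}<C_0\eps$.

\noindent(ii) For $0\le j\le8$,
\[
\sup_M\ell^{2+j}|\nabla^jF|<C_0,\quad\sup_M\ell^{1+\gamma+j}|\nabla^jE|<C_0\eps,\quad\sup_M\ell^{2+\gamma}|\LL_{A_0}E|<C_0\eps^2\lambda_0^{1-\gamma}.
\]
(iii) The velocities given by \eqref{mod} satisfy $|m-\eps|<\eps/10$ and $|\dot p|<\frac12|\dot\lambda|$.
\end{definition}

These conditions are open in $C^{10}$.

\begin{lem}\label{exist}
There is $C_0(d)$ with the following property. Let $A^\flat,o,\delta$ be as in Theorem \ref{main} and let $\eps$ be small. After a sufficiently large dilation of the metric, for every $\lambda_*>0$ there is an admissible $A_0$ such that, in the original metric, $A_0=A^\flat$ outside $B_\delta(o)$ and $\|A_0-A^\flat\|_{W^{1,2}}<\delta$.
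\end{lem}

\begin{proof}
In this proof the implicit constants depend only on $d$. In normal coordinates at $o$ let $A^\sharp=\chi(x/\rho)A_\infty+(1-\chi(x/\rho))A^\flat$, with $\rho$ small. Now dilate the metric. The cone is Yang--Mills for the Euclidean metric. So after a large dilation \eqref{flat} holds, $A^\sharp=A_\infty$ on $B_{10}(o)$, and outside $B_1(o)$ we have $|\nabla^jF_{A^\sharp}|\lesssim1$ and $|\nabla^jE(A^\sharp)|\le\eps$ for $j\le8$.

As in \cite{Yi}, let
\[
T_1(s):=\Lambda Q(s)\int_0^s\frac{1}{z^{d-3}(\Lambda Q(z))^2}\int_0^z(\Lambda Q(\xi))^2\xi^{d-3}\,d\xi\,dz .
\]
Then $T_1=O(s^4)$ at $0$. The form $A_{T_1}$ is smooth and coclosed, solves $\LL A_{T_1}=-Z_0$, and satisfies $|\partial^jA_{T_1}(y)|\lesssim\jy^{1-\gamma-j}$. Take $\lambda_0$ very small and put $b_0=\eps\lambda_0^{2-\gamma}$. Let $A_0=A^\sharp$ for $r\ge8$, and $A_0=A_{u_0}$ for $r\le8$, where
\[
u_0(r)=1+\chi(r/4)\,\big(b_0T_1-W\big)(r/\lambda_0).
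\]
Then $(o,\lambda_0)$ is a centre. Since $b_0\jy^{2-\gamma}\lesssim\eps$ for $r\le8$, condition (i) and the bounds on $F$ hold. All of (ii) holds on $r\ge1$, because $\eps\lambda_0^{1-\gamma}\ge1$.

On $r\le1$ we compute in the variable $y$, first for the Euclidean metric. By \eqref{expand} and $\LL Z_0=0$,
\[
E=b_0Z_0+O(b_0^2\jy^{1-2\gamma}),\qquad\LL_{A_0}E=O(b_0^2\jy^{-1-2\gamma}),
\]
with the corresponding bounds for derivatives. As $1+2\gamma\ge2+\gamma$, these bounds imply those of (ii). By \eqref{metric}, passing to the true metric changes $\nabla^jE$ by $O(\eps\ell^{-1-j})$ and $\LL_{A_0}E$ by $O(\eps\ell^{-3})$ in the variable $x$, which (ii) allows. Next, \eqref{mod} gives $|b-b_0|+\lambda_0|\dot p|\lesssim b_0^2+\lambda_0^2\ll b_0$, which is (iii).

In the original metric, $A_0-A^\flat$ is supported in $r\le2\rho$ and is $O(r^{-1})$, with gradient $O(r^{-2})$. Its $W^{1,2}$ norm is thus $O(\rho^{(d-4)/2})$.
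\end{proof}

Fix an admissible $A_0$. The expected values of $m$ and $b$ are $\bar m(\lambda)$ and $\bar b$, where
\[
\bar m(\rho):=\begin{cases}\eps,&d\ge11,\\\big(\eps^{-1}+\kappa\log_+(\lambda_0/\rho)\big)^{-1},&d=10,\end{cases}
\qquad\bar b:=\bar m(\lambda)\lambda^{2-\gamma}.
\]
For small $\eps$,
\begin{equation}\label{mbar}
0\le\rho\,\bar m'(\rho)\le\tfrac\sigma4\bar m(\rho).
\end{equation}
For $\lambda\le\lambda_0<\lambda_*$ we have $\lambda\le\bar b\le\eps$. If $d=10$, we may also assume $\lambda\le\bar b^{\,N}$ for any fixed $N$.

\begin{definition}
The \emph{bootstrap assumption} holds on $[0,t_1]\subset[0,T)$ if there is a smooth curve of centres $(p(t),\lambda(t))$ of $A(t)$, starting at $(p_0,\lambda_0)$, such that on $[0,t_1]$:

\noindent(B1) the model of $A(t)$ is $\delta_0$-close;

\noindent(B2) $\frac12\bar b\le b\le2\bar b$ and $|\dot p|\le|\dot\lambda|$;

\noindent(B3) $|F|\le K\ell^{-2}$ and $|E|\le K\bar m(\ell)\ell^{-1-\gamma}$ on $M$.
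\end{definition}

We assume this throughout Sections \ref{s5}--\ref{s7}. By (B2), $\lambda$ decreases and $\ell(x,t)$ is nonincreasing in $t$. Moreover
\begin{equation}\label{time}
\operatorname{dist}(p(t),p(t'))\le\lambda(t')\quad(t'\le t),\qquad t_1\le\int_0^{\lambda_0}\frac{2\rho^{\gamma-1}}{\bar m(\rho)}\,d\rho\lesssim\frac{\lambda_0^\gamma}\eps .
\end{equation}

\section{Estimates on the remainder and on the second time derivative}\label{s5}

\subsection{The remainder}

\begin{lem}\label{deriv}
For $j\le8$ we have $|\nabla^jF|\lesssim\ell^{-2-j}$ and $|\nabla^jE|\lesssim\bar m(\ell)\ell^{-1-\gamma-j}$.
\end{lem}

\begin{proof}
This is the usual Bernstein argument (compare \cite{We}). Fix $(x,t)$ and let $\rho=\ell(x,t)$. On $B_{\rho/2}(x)\times[\max(0,t-\rho^2),t]$ we have $\ell\ge\rho/2$. Rescale this cylinder to unit size. Let $S$ be $F$ or $E$, divided by its bound in (B3) at $\ell=\rho$. Then $|S|+|F|\lesssim1$ on the cylinder, and
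\[
(\partial_t+\nabla^*\nabla)\nabla^jS=\sum_{i\le j}(\nabla^iF+\nabla^i\mathrm{Rm})*\nabla^{j-i}S .
\]
Treat $F$ first and then $E$. Suppose the derivatives of $S$ of order less than $j$ are bounded, and let $\zeta$ be a space-time cut-off. For a large constant $C$,
\[
(\partial_t-\Delta)\big(\zeta^2|\nabla^jS|^2+C|\nabla^{j-1}S|^2\big)\lesssim1 .
\]
The maximum principle then bounds $\nabla^jS$ on a smaller cylinder. If the cylinder reaches $t=0$, we use a cut-off in space only, together with Definition \ref{adm}(ii).
\end{proof}

At each fixed time we write the model as $A_Q+a$, in the gauge of Lemma \ref{gauge}. We never differentiate this gauge in time. Let $\hat E(y)$ and $\hat G(y)$ be the forms with components $\chi(2x)\lambda^3E$ and $\chi(2x)\lambda^5G$ at $x=\lambda y$, written in the same gauge. They are supported in $r\le1$, where the model agrees with $A$. Since $A_Q+a$ is bounded in $X_{-1}$, covariant derivatives control the weighted H\"older norms. So Lemma \ref{deriv} and \eqref{mbar} give
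\begin{equation}\label{Ehat}
\|\hat E\|_{X_{\sigma/4-1-\gamma}}\lesssim\bar b .
\end{equation}
Put $\omega:=\lambda^{\sigma/2}$ if $d\ge11$ and $\omega:=\bar b$ if $d=10$. In both cases $\lambda^{\sigma/2}\le\omega\le\bar b^{\sigma/2}$.

\begin{prop}\label{shape}
We have $\|a\|_{X_{-1}}\lesssim\eps$ and $\|a\|_{X_{\sigma/2-1}}\lesssim\omega$.
\end{prop}

\begin{proof}
By \eqref{time}, the elapsed time and the displacement of $p$ are as small as we wish compared with $\eps$. Integrating $\partial_tA=E$ and using Lemma \ref{deriv} and Definition \ref{adm}(i), we get
\[
\|\Phi_{p(t)}^*A(t)-A_\infty\|_{C^4(1\le|x|\le2)}\lesssim\eps .
\]
Write the Euclidean tension of the model as $E(A_Q+a)=\hat E+\varrho$. The error $\varrho$ comes from the cut-offs and from \eqref{metric}. It is supported in $r\le2$, and $|\nabla^j\varrho|\lesssim\eps\ell^2\jy^{-3-j}$ for $j\le2$. Hence
\begin{equation}\label{err}
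\|\varrho\|_{Y_{\nu-3}}\lesssim\eps\lambda^\nu\qquad(0\le\nu\le2).
\end{equation}
By Lemma \ref{deriv}, $|\nabla^j\hat E|\lesssim\bar m(\ell)\ell^{2-\gamma}\jy^{-3-j}$. So $\|\hat E\|_{Y_{-3}}\lesssim\eps$. For $d\ge11$ the same bound gives $\|\hat E\|_{Y_{\sigma/2-3}}\lesssim\omega$, because $\sigma\le2-\gamma$. For $d=10$ this follows from \eqref{Ehat}. Now apply \eqref{rigid}.
\end{proof}

\subsection{The maximum principle}

\begin{prop}\label{Gprop}
On $M\times[0,t_1]$,
\begin{equation}\label{Gbound}
|G|\lesssim\bar m(\lambda)^2\lambda^{1-\gamma}\ell^{-2-\gamma}.
\end{equation}
Consequently, for $t'\le t$ and $\lambda'=\lambda(t')$,
\begin{equation}\label{freeze}
|E(x,t)-E(x,t')|\lesssim\bar m(\lambda')\,\lambda'\,\ell(x,t)^{-2-\gamma}.
\end{equation}
\end{prop}

\begin{proof}
Let $V_A(x,t)$ be the largest eigenvalue of $\RR_A-\mathrm{Ric}$. By \eqref{evol} and Kato's inequality, wherever $G\neq0$,
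\begin{equation}\label{Gsub}
(\partial_t-\Delta-V_A)|G|\lesssim|E||\nabla E| .
\end{equation}
Let $\hat r$ be a smooth nondecreasing function of $r$, equal to $r$ for $r\le\frac12$ and constant for $r\ge1$. In this proof we put $|y|=\hat r/\lambda$, so that $\ell\simeq\lambda\jy$ on all of $M$. With $\phi$ from Lemma \ref{super}, define
\[
\Psi:=\bar b^2\lambda^{-5}\phi(y)\simeq\bar m(\lambda)^2\lambda^{1-\gamma}\ell^{-2-\gamma}.
\]

For the time derivative we use \eqref{mbar}, (B2) and $\Lambda\phi\ge-(2+\gamma)\phi$:
\[
\frac{\lambda^2\partial_t\Psi}{\Psi}\ge b\Big(1+2\gamma-\frac\sigma2+\frac{\Lambda\phi}\phi\Big)-\frac{C\lambda|\dot p|}{\jy}\ge\frac{\gamma-1}4\,\bar b-\frac{C\bar b}{\jy}.
\]

For the spatial part, first let $r\le\frac12$. The function $V_A$ is gauge invariant. By Lemma \ref{kato}, Proposition \ref{shape} and \eqref{metric},
\[
\lambda^2V_A\le V(y)+C\lambda^2+C\begin{cases}\eps\jy^{-2},&d\ge11,\\\bar b\jy^{\sigma/2-2},&d=10.\end{cases}
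\]
The metric changes $\lambda^2\Delta\Psi/\Psi$ by $O(\lambda^2)$. For small $\eps$, Lemma \ref{super} therefore gives, in all dimensions,
\[
\frac{\lambda^2(-\Delta-V_A)\Psi}{\Psi}\ge cH(y)-C\lambda^2-\frac{C\bar b}{\jy}.
\]
This also holds for $r\ge\frac12$, because there $|\Delta\Psi|+|V_A|\Psi\lesssim\Psi$ and $H\lesssim\lambda^2$.

Now $\lambda^2\ll\bar b$. By Young's inequality, $\bar b\jy^{-1}\le\bar b^{2/5}(\bar b+\jy^{-5/2})\le\eps^{2/5}(\bar b+H)$. So all negative terms are absorbed, and
\[
(\partial_t-\Delta-V_A)\Psi\gtrsim\lambda^{-2}H\Psi .
\]
On the other hand, Lemma \ref{deriv}, \eqref{mbar} and \eqref{sigma} give
\[
|E||\nabla E|\lesssim\lambda^{-7}\bar b^2\jy^{\sigma/2-3-2\gamma}\simeq\lambda^{-2}\jy^{\sigma/2-1-\gamma}\Psi\lesssim\lambda^{-2}H\Psi .
\]
At $t=0$ we have $|G|\lesssim\Psi$ by Definition \ref{adm}(ii). So a large multiple of $\Psi$ is a positive supersolution for \eqref{Gsub} which lies above $|G|$ initially. The comparison principle applies, since $\Psi$ is $C^1$ and piecewise smooth, and $G$ and $V_A$ are bounded on $M\times[0,t_1]$. This proves \eqref{Gbound}.

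Finally, $\ell(x,s)\ge\ell(x,t)$ for $s\le t$, and $ds\simeq\lambda^{\gamma-1}\bar m(\lambda)^{-1}|d\lambda|$. Hence
\[
\int_{t'}^t|G(x,s)|\,ds\lesssim\ell(x,t)^{-2-\gamma}\int_0^{\lambda'}\bar m(\rho)\,d\rho ,
\]
which gives \eqref{freeze}.
\end{proof}

\section{Modulation estimates}\label{s6}

Let $\theta:=\frac23(\gamma-1)$ and $\eta:=\bar b^\theta+\omega$. Then $\eta\lesssim\bar b^{\sigma/2}$, and $\eta\lesssim\bar b^{2/3}$ if $d=10$.

\begin{prop}\label{velocity}
We have $\|\hat E-bZ_0\|_{X_{\vartheta-1-\gamma}}+\lambda|\dot p|\lesssim\bar b\,\eta$.
\end{prop}

\begin{proof}
By \eqref{Gbound}, and by Lemma \ref{deriv} applied to $G=-\LL_AE$,
\[
|\hat G|\lesssim\bar b^2\jy^{-2-\gamma},\qquad|\nabla^j\hat G|\lesssim\bar b\jy^{\sigma/4-3-\gamma-j}\quad(j\le6).
\]
Let $\|\cdot\|_j$ be the scale-invariant covariant $C^j$ norm on the ball of radius $\frac12\jy$ about $y$. Since $\theta\le\frac23$, interpolation gives
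\[
\|\hat G\|_2\lesssim\|\hat G\|_0^{2/3}\|\hat G\|_6^{1/3}\le\|\hat G\|_0^\theta\|\hat G\|_6^{1-\theta}\lesssim\bar b^{1+\theta}\jy^{\theta+\sigma/4-3-\gamma}.
\]
As $\theta+\frac\sigma4\le\vartheta$, we obtain $\|\hat G\|_{Y_{\vartheta-3-\gamma}}\lesssim\bar b^{1+\theta}$.

By $\LL_AE=-G$, the form $\LL\hat E+\hat G$ consists of terms containing $a$, terms coming from the metric, and derivatives of the cut-off. Compared with the bound $\bar b\jy^{\sigma/4-3-\gamma}$ for $\nabla^2\hat E$, the first kind gains a factor $\omega\jy^{\sigma/2}$ by Proposition \ref{shape}. The other two gain a factor $\ell^2\lesssim\omega\jy^{\sigma/2}$. The same holds in the H\"older norms, so
\[
\|\LL(\hat E-bZ_0)\|_{Y_{\vartheta-3-\gamma}}\lesssim\bar b\,\eta .
\]
The first equation in \eqref{mod} gives $\pi_0(\hat E-bZ_0)=O(\omega\bar b)$. Now \eqref{lin1} gives the bound on $\hat E-bZ_0$. Since $\pi_k(Z_0)=0$ for $k\ge1$, the second equation in \eqref{mod} gives
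\[
\lambda|\dot p|\lesssim\sum_{k=1}^d|\pi_k(\hat E-bZ_0)|+\omega\bar b\lesssim\bar b\,\eta .\qedhere
\]
\end{proof}

\begin{prop}\label{slowm}
If $t'\le t\le t_1$ and $\lambda(t)\ge\frac12\lambda(t')$, then
\[
\Big|\frac{m(t)}{m(t')}-1\Big|\lesssim\bar b(t')^{\sigma/4}.
\]
\end{prop}

\begin{proof}
Let $R=\bar b(t')^{-\sigma/4}$, and choose a point $x$ at distance $\rho=R\lambda(t')$ from $p(t')$. Since $\lambda\le\bar b$, we have $\rho\le R^{-1}\ll1$. For $s\in\{t',t\}$, the distance from $x$ to $p(s)$ is $\rho(1+O(R^{-1}))$ by \eqref{time}. Also $\eta R^\vartheta\lesssim R^{-1}$. Hence Proposition \ref{velocity} and \eqref{Zasym} give
\[
|E(x,s)|=c_Z\,m(s)\,\rho^{-1-\gamma}\big(1+O(R^{-1})\big).
\]
By \eqref{freeze}, the two values of the left side differ by $O(R^{-1}m(t')\rho^{-1-\gamma})$.
\end{proof}

For $d\ge11$ these errors are summable over dyadic values of $\lambda$. For $d=10$ they are not, and we must find the drift of $m=b$.

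\section{Improved modulation estimate in dimension ten}\label{s7}

In this section $d=10$. We write $b$ in place of $\bar b$ in error terms, as (B2) allows.

\begin{prop}\label{ten}
We have
\begin{equation}\label{law}
\frac{1+O(b(t_1)^{\sigma/4})}{b(t_1)}=\frac{1+O(\eps^{\sigma/4})}{b(0)}+\kappa\int_{\lambda(t_1)}^{\lambda_0}\big(1+O(\bar m(\rho)^{\sigma/4})\big)\frac{d\rho}\rho .
\end{equation}
\end{prop}

\subsection{The non-equivariant part of the remainder}
The group $SO(10)$ acts on forms by rotating the base and conjugating the values. Let $\Pi$ be the average over this action. It commutes with $\LL$ and is bounded on the weighted spaces. Its range consists of the forms $A_u$, because $\R^{10}\otimes\mathfrak{so}(10)$ has a one-dimensional space of $SO(9)$-invariant vectors. Put $a^\perp:=a-\Pi a$.

\begin{lem}\label{perp}
We have $\|a^\perp\|_{X_{\sigma-1}}\lesssim b^{1+2\sigma/3}$.
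\end{lem}

\begin{proof}
Since $\Pi Z_0=Z_0$,
\[
\LL a^\perp=(1-\Pi)\big(N(a)-\varrho-(\hat E-bZ_0)\big).
\]
The form $\hat E-bZ_0$ is $O(b^{5/3})$ in $Y_{-9/4}$ by Proposition \ref{velocity}, and $O(b)$ in $Y_{\sigma/4-3}$ by \eqref{Ehat}. Taking the geometric mean with exponents $\sigma$ and $1-\sigma$, we see that it is $O(b^{1+2\sigma/3})$ in $Y_{\sigma-3}$. In the same space $N(a)$ and $\varrho$ are $O(b^2)$, by Proposition \ref{shape} and \eqref{err}. By symmetry, $\pi_0(a^\perp)=0$ and $\pi_k(a^\perp)=\pi_k(a)$ for $k\ge1$. The latter are $O(b^2)$ by \eqref{piquad}. Now apply \eqref{lin2}.
\end{proof}

\subsection{A heat equation for the Euler form}
Let $\mathrm{Pf}$ be the Pfaffian on $\mathfrak{so}(10)$. The $10$-form $\mathrm{Pf}(F_{A_u})$ is a nonzero constant times $k_{rad}k_{tan}^4\,dx$. So we can normalize $\mathrm{Pf}$ and choose a constant $q_0$ such that the gauge-invariant function
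\[
q_B(r):=q_0-\int_{B_r}\mathrm{Pf}(F_B)
\]
of a connection $B$ on $\R^{10}$ satisfies
\[
q_{A_u}=\Theta(1-u),\qquad\Theta(w):=\int_0^w(1-z^2)^4\,dz .
\]
Its variation in the direction $\beta$ is $\delta q_B[\beta](r)=-5\int_{\partial B_r}\mathrm{Pf}(\beta,F,F,F,F)$, where $\mathrm{Pf}$ is polarized. If $|F|\lesssim r^{-2}$, then
\begin{equation}\label{dq}
|\delta q_B[\beta](r)|\lesssim r\sup_{\partial B_r}|\beta| .
\end{equation}
Let $\Delta_4=\partial_r^2+\frac3r\partial_r$ be the radial Laplacian of $\R^4$, so that $\Delta_4(r^2q)=r^2q''+7rq'+8q$. With the Euclidean tension $E(B)$, define
\[
\DD_B(r):=r^2\delta q_B[E(B)]-\Delta_4(r^2q_B).
\]
This quantity is invariant under gauge transformations, rotations and scaling. By Stokes' theorem, $q_0-q_B(r)$ is the integral of the Chern--Simons form over $\partial B_r$. So $\DD_B(1)$ is the integral over the unit sphere of a polynomial in the $2$-jet of $B$.

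For $B=A_u$ and $w=1-u$, equation \eqref{eqv} gives
\begin{equation}\label{Deq}
\DD_{A_u}=8w(1-w^2)^5-8\Theta(w)+8w(1-w^2)^3(\Lambda w)^2 .
\end{equation}
This polynomial in $(w,\Lambda w)$ vanishes to third order at the origin. In particular $\DD_Q:=\DD_{A_Q}=O((1+r)^{-6})$. We also have $\DD_Q=-\Delta_4(r^2\Theta(W))$ and $\Delta_4(r^2W)=8W^3$. The function $r^2(\Theta(W)-W)=O(r^{-4})$ has no flux at infinity in $\R^4$. Therefore, by \eqref{kappa},
\begin{equation}\label{mass}
\int_0^\infty\DD_Q\,r^3\,dr=-8\int_0^\infty W^3r^3\,dr=-\alpha\kappa .
\end{equation}

Now let $q(r,t)$ be the function $q_B(r)$ for $B=\Phi_{p(t)}^*A(t)$. We regard
\[
v:=\chi(2r)\,r^2q,\qquad f:=\partial_tv-\Delta_4v
\]
as radial functions on $\R^4$. Below, $y=r/\lambda$ is a scalar.

\begin{lem}\label{vf}
For $r\le\frac12$,
\begin{align}
|\partial_tv+2\alpha b|&\lesssim b\jy^{-2}+b^{5/3}\jy^{3/4}+b^{8/3}\jy^{1+\sigma},\label{vt}\\
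|f-\DD_Q(y)|&\lesssim b\jy^{\sigma-4}+b^3\jy^{3\sigma}+b^{2+4\sigma/3}\jy^{2\sigma}\notag\\
&\qquad+b^{5/3}\jy^{-1}+b^{8/3}\jy^{1+\sigma}+\lambda^2y^2.\label{fest}
\end{align}
For $r\ge\frac12$ we have $|\partial_tv|+|f|\lesssim\lambda^{-1}$.
\end{lem}

\begin{proof}
For $r\le\frac12$ we have $\partial_tv=r^2\delta q[E]+\mu$, where $\mu$ is due to the motion of the ball $B_r(p(t))$. Its boundary moves with normal speed at most $|\dot p|$. By Proposition \ref{shape},
\[
|\mathrm{Pf}(F)|\lesssim|i_{\partial_r}F||F|^4\lesssim(\jy^{-2}+b\jy^\sigma)\ell^{-10}.
\]
Since $\lambda|\dot p|\lesssim b^{5/3}$ by Proposition \ref{velocity},
\[
|\mu|\lesssim r^{11}|\dot p|\sup_{\partial B_r}|\mathrm{Pf}(F)|\lesssim b^{5/3}\jy^{-1}+b^{8/3}\jy^{1+\sigma}.
\]

By invariance, $r^2\delta q[E]=y^2\delta q_{A_Q+a}[\hat E](y)$. Replacing $\hat E$ by $bZ_0$ costs $O(b^{5/3}\jy^{3/4})$, by \eqref{dq} and Proposition \ref{velocity}. Dropping $a$ then costs $O(b^2\jy^\sigma)$. What remains is
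\[
-b\,y^2\,\Theta'(W)\Lambda Q=-2\alpha b+O(b\jy^{-2}).
\]
This proves \eqref{vt}.

By \eqref{metric} and \eqref{dq}, replacing $E$ by the Euclidean tension changes $r^2\delta q[E]$ by $O(r^2)$. So
\[
f=\DD_{A_Q+a}(y)+\mu+O(\lambda^2y^2).
\]
The derivative of $B\mapsto\DD_B(y)$ at the equivariant connection $A_Q+\Pi a$ is an $SO(10)$-invariant linear functional. It therefore vanishes on $a^\perp$. By Taylor's formula and Lemma \ref{perp},
\[
|\DD_{A_Q+a}-\DD_{A_Q+\Pi a}|\lesssim b^{2+4\sigma/3}\jy^{2\sigma}.
\]
By \eqref{Deq} and Proposition \ref{shape},
\[
|\DD_{A_Q+\Pi a}-\DD_Q|\lesssim(\jy^{-4}+b^2\jy^{2\sigma})\,b\jy^\sigma .
\]
This proves \eqref{fest}. The last claim follows from Lemma \ref{deriv} and $|\dot p|\le\lambda^{-1}$.
\end{proof}

\subsection{Proof of Proposition \ref{ten}}
Regard $b$ as a function of $\lambda\in[\lambda(t_1),\lambda_0]$, and extend it by the constant $b(t_1)$ to smaller $\lambda$. Put
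\[
\tau(t):=\int_0^{\lambda(t)}\frac{\rho\,d\rho}{b(\rho)},\qquad\text{so that}\quad\dot\tau=-1 .
\]
Iterating Proposition \ref{slowm} gives $|\log(b(\lambda)/b(\rho))|\lesssim b(\lambda)^{\sigma/4}(1+\log(\lambda/\rho))$ for $\rho\le\lambda$. Hence
\begin{equation}\label{tau}
\tau=\frac{\lambda^2}{2b}\big(1+O(b^{\sigma/4})\big).
\end{equation}
Let $\Gamma=(4\pi\tau)^{-2}e^{-r^2/4\tau}$, a backward heat kernel of $\R^4$, and let
\[
I(t):=\int_{\R^4}v\,\Delta_4\Gamma,\qquad\Delta_4\Gamma=-\frac1{8\pi^2\tau^3}\Big(1-\frac{r^2}{8\tau}\Big)e^{-r^2/4\tau}.
\]
Integration by parts gives
\[
I=\int_{\R^4}(\partial_tv-f)\,\Gamma,\qquad\dot I=\int_{\R^4}f\,\Delta_4\Gamma .
\]
Since $\tau\lesssim\lambda$, the region $r\ge\frac12$ contributes less than any power of $\lambda$ to these integrals. By \eqref{tau}, $r^2/\tau\simeq by^2$. We shall use
\[
\int_0^\infty\jy^ke^{-cby^2}y^3\,dy\simeq b^{-2-k/2}\qquad(k>-4).
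\]

Against $e^{-cby^2}y^3dy$, the six terms in \eqref{fest} have integrals of order
\[
b^{1-\sigma/2},\quad b^{1-3\sigma/2},\quad b^{\sigma/3},\quad b^{1/6},\quad b^{1/6-\sigma/2},\quad\lambda^2b^{-3}.
\]
All of these are $O(b^{\sigma/3})$, because $\sigma\le\frac16$. In the integral of $\DD_Q$, replacing the factor $(1-\frac{r^2}{8\tau})e^{-r^2/4\tau}$ by $1$ costs
\[
\int_0^\infty\jy^{-6}\min(1,by^2)\,y^3\,dy\lesssim b|\log b| .
\]
The volume element of $\R^4$ is $2\pi^2\lambda^4y^3dy$. So \eqref{mass} and \eqref{tau} give
\[
\dot I=\frac{\alpha\kappa\lambda^4}{4\tau^3}\big(1+O(b^{\sigma/3})\big)=\frac{2\alpha\kappa b^3}{\lambda^2}\big(1+O(b^{\sigma/4})\big).
\]

The same estimates give $\int|f|\Gamma\lesssim\lambda^4\tau^{-2}\lesssim b^2$. The kernel $\Gamma$ has mass one, and $\int\jy^k\Gamma\simeq b^{-k/2}$ for $k>-4$. So \eqref{vt} gives
\[
I=-2\alpha b\,\big(1+O(b^{1/4})\big).
\]
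Combining the last two formulas, we obtain
\[
\frac d{dt}\Big(-\frac{2\alpha}I\Big)=\frac{\kappa b}{\lambda^2}\big(1+O(b^{\sigma/4})\big)=-\kappa\frac{\dot\lambda}\lambda\big(1+O(b^{\sigma/4})\big).
\]
Integration over $[0,t_1]$ gives \eqref{law}.\qed

\section{Improved bootstrap and conclusion}\label{s8}

\begin{prop}\label{improve}
For suitable $K$, $\eps$ and $\lambda_*$, the bootstrap assumption on $[0,t_1]$ implies that on $[0,t_1]$ the model is $\frac12\delta_0$-close and
\[
\tfrac34\bar b\le b\le\tfrac54\bar b,\qquad|\dot p|\le\tfrac12|\dot\lambda|,\qquad|F|\le\tfrac K2\ell^{-2},\qquad|E|\le\tfrac K2\bar m(\ell)\ell^{-1-\gamma}.
\]
\end{prop}

\begin{proof}
The closeness follows from Proposition \ref{shape}, and the bound on $\dot p$ from Proposition \ref{velocity}.

\emph{Bound for $b$.} For $d\ge11$, summing Proposition \ref{slowm} over dyadic values of $\lambda$ gives
\begin{equation}\label{mconv}
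\Big|\log\frac{m(t)}{m(t')}\Big|\lesssim\big(\eps\lambda(t')^{2-\gamma}\big)^{\sigma/4}\qquad(t'\le t).
\end{equation}
We take $t'=0$ and use $|m(0)-\eps|<\eps/10$. For $d=10$ we apply \eqref{law} on each interval $[0,t]$ and compare with the definition of $\bar m$.

\emph{Bound for $F$.} From now on $C_1$ depends only on $d$, while $C_K$ may depend on $K$. For $r\le1$, (B1) gives $|F|\le C_1\ell^{-2}$. If $r\ge1$, then $\ell=1$ at this point at all earlier times. So $|F|\le C_0+C_Kt\le C_0+1$, by \eqref{evol}, Lemma \ref{deriv} and \eqref{time}.

\emph{Bound for $E$.} Let $R=R(K)$ be large. Fix $(x,t)$ and write $\ell=\ell(x,t)$. If $\ell\ge R\lambda_0$, then $\bar m(\ell)=\eps$. Definition \ref{adm}(ii) and \eqref{freeze} with $t'=0$ then give
\[
|E(x,t)|\le(C_0+C_KR^{-1})\,\bar m(\ell)\ell^{-1-\gamma}.
\]
If $\ell<R\lambda_0$, choose $t'\le t$ with $\lambda':=\lambda(t')=\max(\lambda(t),\ell/R)$. By \eqref{time},
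\[
\lambda'\le\ell\le\ell(x,t')\le(R+2)\lambda'<\tfrac12 .
\]
Proposition \ref{velocity} at time $t'$, together with $b\le2\bar b$, gives
\[
|E(x,t')|\le\big(C_1+C_K\eps^{\sigma/2}R^\vartheta\big)\,\bar m(\ell)\ell^{-1-\gamma}.
\]
Either $t'=t$, or $\lambda'=\ell/R$. In the second case \eqref{freeze} gives
\[
|E(x,t)-E(x,t')|\le C_KR^{-1}\bar m(\ell)\ell^{-1-\gamma}.
\]
We take $K=2(C_0+C_1+2)$, then $R\ge C_K$, then $\eps$ with $C_K\eps^{\sigma/2}R^\vartheta\le1$, and finally $\lambda_*$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $K$ and $\eps$ as above. Let $\mathcal O$ be the union of the sets of admissible connections, over all dilations satisfying \eqref{flat} and all choices of $o$, frame and trivialization. It is open in $C^{10}$, and Lemma \ref{exist} gives the last assertion of the theorem.

Let $A_0\in\mathcal O$. The inequalities (B1)--(B3) are strict at $t=0$, so the bootstrap assumption holds for a short time. Suppose that it holds on $[0,t_1]$ for all $t_1<t_2$, where $t_2<T$. The curvature is bounded up to $t_2$, so $\lambda$ is bounded below by \eqref{centre}. Thus $(p,\lambda)$ converges to a centre of $A(t_2)$. By Proposition \ref{improve} and continuity, (B1)--(B3) are strict at $t_2$, and they persist beyond $t_2$. Hence the bootstrap assumption holds on all of $[0,T)$.

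By \eqref{time}, $T<\infty$. If $\lambda$ had a positive limit, (B3) would bound the curvature and the solution would extend. So $\lambda\to0$. By \eqref{time}, $p(t)$ converges to a point $p_T$ with $\operatorname{dist}(p(t),p_T)\le\lambda(t)$.

\emph{The profile.} Since $\omega\to0$, Proposition \ref{shape} gives the convergence in (i). The size of $\sup|F|$ follows from \eqref{centre} and (B3).

\emph{The rate.} For $d\ge11$, \eqref{mconv} shows that $m(t)$ has a limit $m_T>0$. Integrating $\frac d{dt}\lambda^\gamma=-\gamma m$ gives $\lambda^\gamma\sim\gamma m_T(T-t)$. For $d=10$, \eqref{law} gives $b^{-1}\sim\kappa|\log\lambda|$. Hence
\[
T-t=\int_0^{\lambda}\frac{\rho\,d\rho}{b(\rho)}\sim\frac\kappa2\lambda^2|\log\lambda| .
\]
It follows that $|\log\lambda|\sim\frac12|\log(T-t)|$, and we obtain \eqref{rates}. In both cases $(T-t)\lambda^{-2}\to\infty$, so the blow-up is of type II.

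\emph{The limit at time $T$.} By (B3), the curvature is bounded on compact subsets of $M\setminus\{p_T\}$ for $t$ near $T$. The argument of Lemma \ref{deriv} then bounds all covariant derivatives of $F$ there, so $A(t)$ converges smoothly.

To identify the tangent flow, fix an annulus in $\R^d\setminus\{0\}$ and a large $R$. For small $\rho$, choose $t'$ with $\lambda(t')=\rho/R$. Then $T-t'\simeq\lambda(t')^2/\bar b(t')$, so $(T-t')/\rho^2\to\infty$ as $\rho\to0$. Rescale by $\rho$ around $p_T$. By (i), in a suitable gauge $A(t')$ is within $O(R^{-1})+o(1)$ of $A_\infty$ in $C^2$ on the annulus. By Lemma \ref{deriv} and \eqref{mbar}, on the annulus and for $j\le2$,
\[
\rho^{1+j}\int_{t'}^T|\nabla^jE|\,dt\lesssim\bar m(\rho)\rho^{-\gamma}(T-t')\lesssim R^{\sigma/4-\gamma}\le R^{-1}.
\]
So in the same gauge, $A(t)$ stays within $O(R^{-1})+o(1)$ of $A_\infty$ for all $t\in[t',T)$. Letting $\rho\to0$ and then $R\to\infty$ proves (iii).
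\end{proof}

\end{document}
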